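# Few Traces Decomposition of Map Graphs with Applications

Claude

*Autonomous unpublished manuscript*

## Abstract

Fomin, Lokshtanov, Panolan, Saurabh and Zehavi solved Connected Planar $\mathcal F$-Deletion, Longest Cycle/Path and Cycle Packing on map graphs in time $2^{O(\sqrt k\log k)}n^{O(1)}$. They asked whether the logarithm can be removed, and whether Exact $k$-Cycle has a subexponential algorithm. We solve all these problems, Exact $k$-Cycle included, deterministically in time $2^{O(\sqrt k)}n^{O(1)}$. For Exact $k$-Cycle this bound is new even on planar graphs.

The main new tool is a decomposition theorem. *In a planar graph one can list $2^{O(\sqrt k)}n^{O(1)}$ pieces with prescribed boundary traces of size $O(\sqrt k)$, so that every set of $k$ vertices follows the list throughout some branch decomposition.* The dependence on $k$ is optimal. We also prove a randomized version for graphs excluding a fixed minor. It yields time $2^{O(\sqrt k)}n^{O(1)}$ for weighted Directed $k$-Path on these graphs, removing the polylogarithmic factors from the exponents of earlier algorithms.

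## 1 Introduction

This paper concerns the precise dependence on the parameter in subexponential algorithms on map graphs. A map graph [CGP02] records which regions of a map touch, where touching at a single point counts. Equivalently, $G$ is a map graph if there is a planar bipartite graph $B$, with $V(G)$ as one side, such that two vertices are adjacent in $G$ exactly when they have a common neighbour in $B$. The class contains all planar graphs and all complete graphs.

On planar graphs, bidimensionality [DFHT05] and sphere-cut decompositions [DPBF10] solve Feedback Vertex Set, Longest Cycle/Path and Cycle Packing in time $2^{O(\sqrt k)}n^{O(1)}$. Large cliques obstruct this approach on map graphs. After algorithms with exponent $O(k^{0.75}\log k)$ for some of these problems [FLS12], Fomin, Lokshtanov, Panolan, Saurabh and Zehavi [FLPSZ19] reached exponent $O(\sqrt k\log k)$ for all of them. They asked for exponent $O(\sqrt k)$.

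The logarithm was later removed for Longest Cycle/Path on unit disk graphs [FLPSZ20]. On map graphs, de Berg et al. [BKMT23] solved Independent Set and Feedback Vertex Set in time $2^{O(\sqrt n)}$. Together with the $2k$-vertex kernel, this settles Vertex Cover. We know of no such improvement for the other problems.

A second question of [FLPSZ19] concerns Exact $k$-Cycle, which asks for a cycle on exactly $k$ vertices. Here a large grid minor decides nothing, so the problem is difficult already on planar graphs. Pattern covering [FLMPPS22] solves it there in randomized time $2^{O(\sqrt k\log^2k)}n^{O(1)}$. Deterministic algorithms for small planar patterns with exponent $\widetilde O(\sqrt k)$ appear in [Ned20, BFG26], where $\widetilde O$ hides powers of $\log k$. Marx, Pilipczuk and Pilipczuk [MPP26] recently obtained randomized algorithms with exponent $\widetilde O(\sqrt k)$ on minor-free graphs and on map graphs.

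### Our results and methods

**Our results.** We solve every problem in Table 1 in time $2^{O(\sqrt k)}n^{O(1)}$. As in [FLPSZ19], a map graph is given together with the graph $B$. Thorup [Tho98] announced a polynomial-time algorithm that finds such a representation from $G$ alone.

For a fixed finite family $\mathcal F$ containing a planar graph, Planar $\mathcal F$-Deletion is the following problem. Unlike [FLPSZ19], we do not require the members of $\mathcal F$ to be connected.

> **Input:** A graph $G$ and an integer $k$.
> **Question:** Can we delete at most $k$ vertices so that no member of $\mathcal F$ is a minor of the remaining graph?

| Problem | Graphs | Exponent $O(\sqrt k)$ | Previous exponent |
|---|---|---|---|
| Feedback Vertex Set, Planar $\mathcal F$-Deletion | map | Thm 5.1 | $O(\sqrt k\log k)$ [FLPSZ19] |
| Connected Vertex Cover, Connected Feedback Vertex Set | map | Thm 5.1 | $O(\sqrt k\log k)$ [FLPSZ19] |
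| Longest Cycle/Path | map | Thm 6.1 | $O(\sqrt k\log k)$ [FLPSZ19] |
| Cycle Packing | map | Thm 7.1 | $O(\sqrt k\log k)$ [FLPSZ19] |
| Exact $k$-Cycle | map | Thm 6.1 | $\widetilde O(\sqrt k)$, randomized [MPP26] |
| Weighted Directed $k$-Path/Cycle | planar | Cor. 6.3 | $O(\sqrt k\log^2k)$, randomized [FLMPPS22] |
| Weighted Directed $k$-Path/Cycle | minor-free | Thm 8.1, randomized | $\widetilde O(\sqrt k)$, randomized [MPP26] |

*Table 1. Our algorithms are deterministic except in the last row.*

The exponent $\sqrt k$ has traditionally been called optimal on the strength of the Exponential Time Hypothesis. That hypothesis has recently been reported false (see [Ope26] and the discussion in [ALSX26]). We use neither the hypothesis nor its refutation, and we claim no lower bound on running times. Any improvement of the exponents in Table 1 would also be an improvement on planar graphs.

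**Methods.** All our computations on map graphs take place in $B$. We describe a solution by a constant number of subgraphs of $B$, each of bounded treewidth. Such a subgraph, drawn in a disk with $t$ vertices on its boundary, can behave in only $2^{O(t)}$ ways. This extends an argument of Baste, Sau and Thilikos [BST20] for hitting minors in planar graphs. A cycle of $G$ becomes an Euler tour, and a suitably chosen cycle packing becomes a cactus with pendant edges. These descriptions replace the crossing lemmas of [FLPSZ19].

For Exact $k$-Cycle the treewidth of $B$ may be huge. Following [Ned20, MPP26], we allow large separators that the solution meets in few vertices. Guessing these vertices one at a time costs a logarithm, which we avoid as follows.

A random line through a circle packing hits each vertex $v$ with some probability $w(v)$, and $\sum_v w(v)^2=O(1)$. This underlies the geometric proofs of the separator theorem [MTTV97, Har11]. Give $v$ the weight $\sqrt k\,w(v)$. In expectation, the vertices on the line have total weight $O(\sqrt k)$, and the solution vertices on the line have total *reciprocal* weight at most $\sqrt k$. Only $2^{O(\sqrt k)}$ subsets of the line have such a small reciprocal weight.

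Section 3 turns this observation into a decomposition, and Section 4 gives the dynamic program. Sections 5–7 contain the applications to map graphs. Section 8 treats minor-free graphs.

## 2 Preliminaries

**Standard notation.** Graphs are simple unless stated otherwise. In running times, $n$ is the input size. For a function $\omega$ and a set $X$, we write $\omega(X)=\sum_{v\in X}\omega(v)$. If $\omega$ is positive, we also write $\bar\omega(X)=\sum_{v\in X}1/\omega(v)$.

For $F\subseteq E(H)$, let $V(F)$ be the set of ends of edges in $F$, and let $H[F]=(V(F),F)$. The *boundary* of $F$ is
$$\partial F=V(F)\cap V(E(H)\setminus F).$$
A *branch decomposition* of $F$ is a rooted binary tree whose nodes are nonempty edge sets. Its root is $F$, its leaves are singletons, and each inner node is the disjoint union of its two children. A branch decomposition of $H$ is one of $E(H)$.

**Planar graphs and map graphs.** The vertices of $B$ outside $V(G)$ are called *special*, and $G$ is the *half-square* of $B$. A cycle of length $2\ell\ge6$ in $B$ gives a cycle of length $\ell$ in $G$ on its non-special vertices.

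An edge set $F$ is *flat* if $H[F]$ can be drawn without crossings in a closed disk with $\partial F$ on the bounding circle. To test this and find a drawing, add a vertex adjacent to all of $\partial F$ and test planarity.

**Proposition 2.1** ([RST94, GT12]). *Given a planar graph $H$ and an integer $g$, one can in polynomial time either find a $g\times g$ grid minor or certify that $\mathrm{tw}(H)<5g$.*

**Proposition 2.2** (sphere-cut decompositions [ST94, DPBF10]). *Given a 2-connected planar graph $H$, one can in polynomial time find a branch decomposition in which every node $F$ is flat and satisfies $|\partial F|\le\mathrm{tw}(H)+1$.*

A planar graph $H$ on at least three vertices can be made 2-connected by adding edges, keeping it planar and of treewidth at most $\max\{\mathrm{tw}(H),2\}$. First connect its components. Then, while there is a cut vertex $v$, join two neighbours of $v$ that are consecutive around $v$ and lie in different components of $H-v$. The result of such a step is a clique-sum of the two sides and a triangle, which gives the treewidth bound.

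**Proposition 2.3** (Koebe's theorem in the algorithmic form of [Moh93]; see [DLQ20] for the bound on the radii). *Let $H$ be a planar triangulation on $N\ge4$ vertices. There are closed disks $D_v$ with disjoint interiors and radii $1\le r_v\le2^{O(N\log N)}$ such that $D_u$ and $D_v$ touch whenever $uv\in E(H)$. Their centres and radii can be approximated within additive error $\delta$, deterministically, in time polynomial in $N$ and $\log(1/\delta)$.*

If $c_u,c_v$ are the centres, the contact point of the edge $uv$ is $p_{uv}=(r_vc_u+r_uc_v)/(r_u+r_v)$. It can therefore be approximated in the same way.

**Coloured graphs and logic.** A *coloured graph* has its vertices and edges coloured from a fixed finite set.

**Proposition 2.4** ([Tur84, HW74]). *Up to colour-preserving isomorphism, there are $2^{O(N)}$ coloured planar graphs on at most $N$ vertices. Isomorphism of such graphs can be tested in polynomial time.*

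CMSO is monadic second-order logic with quantification over vertex sets and edge sets, tests for colours, and tests for cardinalities modulo constants. In CMSO$_1$, only vertices and vertex sets are quantified.

Fix a sentence $\varphi$. Let $J,J'$ be coloured graphs with ordered boundaries of the same size and colours. They are *interchangeable* if gluing any coloured graph to $J$ along the boundary gives a model of $\varphi$ exactly when gluing it to $J'$ does.

**Proposition 2.5** ([Cou90]). *Fix a CMSO sentence $\varphi$ and integers $b,\eta$. Coloured graphs with at most $b$ boundary vertices fall into finitely many types, such that graphs of the same type are interchangeable. For a graph of treewidth at most $\eta$, its type and whether it satisfies $\varphi$ can be computed in polynomial time.*

## 3 Few Traces Decomposition of Planar Graphs

In this section we construct a short list of pieces that contains a good decomposition for every small vertex set.

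**Definition 3.1.** A *scheme of width $t$* for $H$ is a set $\mathcal S$ of pairs $(F,X)$ with $\emptyset\ne F\subseteq E(H)$, $X\subseteq\partial F$ and $|X|\le t$. It is *flat* if all its sets $F$ are flat. It *captures* $P\subseteq V(H)$ if $H$ has a branch decomposition in which every node $F$ satisfies $(F,P\cap\partial F)\in\mathcal S$.

**Theorem 3.2.** *Given a planar triangulation $H$ on at least four vertices and an integer $m\ge1$, one can compute in time $2^{O(\sqrt m)}n^{O(1)}$ a flat scheme of width $O(\sqrt m)$ that captures every set of at most $m$ vertices.*

The dependence on $m$ is optimal. Let $H$ have $m$ vertices and contain the $\sqrt m\times\sqrt m$ grid. Every branch decomposition of $H$ has a node $F$ with $|\partial F|=\Omega(\sqrt m)$. For such an $F$, a pair $(F,X)$ agrees with only a $2^{-\Omega(\sqrt m)}$ fraction of all vertex sets. Hence a scheme capturing all of them has size $2^{\Omega(\sqrt m)}$.

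We begin with the counting lemma. For positive rational weights $\omega$ on a set $Z$, define
$$\mathrm{Tr}_t(Z,\omega)=\{X\subseteq Z:\ \bar\omega(X)\le t\}.$$

**Lemma 3.3.** *If $\omega(Z)\le t$, then $\mathrm{Tr}_t(Z,\omega)$ has at most $e^{2t}$ members, each of size at most $t$. It can be listed in time $2^{O(t)}n^{O(1)}$.*

*Proof.* For a member $X$, the Cauchy–Schwarz inequality gives $|X|^2\le\omega(X)\bar\omega(X)\le t^2$. Since $e^{-1/x}\le x$ for $x>0$,
$$|\mathrm{Tr}_t(Z,\omega)|\le\sum_{X\subseteq Z}e^{t-\bar\omega(X)}=e^t\prod_{v\in Z}\bigl(1+e^{-1/\omega(v)}\bigr)\le e^{t+\omega(Z)}\le e^{2t}.$$
The family is closed under subsets, so it can be listed by adding one element at a time. ∎

For the rest of the section, fix a packing from Proposition 2.3 and put
$$\mu=\lceil\sqrt m\,\rceil,\qquad t=200\mu,\qquad \delta=\frac1{200|E(H)|}.$$
For each edge $e$, compute a rational point $q_e$ with $\|q_e-p_e\|_\infty\le\delta$.

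Let $F$ be a set of at least two edges. Let $L_F$ be the length of a longer side of the axis-parallel bounding box of $\{q_e:e\in F\}$, and let $\xi_F$ be the coordinate along that side. For $v\in V(F)$, let $I_F(v)$ be the smallest interval containing $\xi_F(q_e)$ for all edges $e$ of $H$ at $v$. Define
$$w_F(v)=\min\{1,\ |I_F(v)|/L_F\},\qquad \omega_F(v)=\mu\,w_F(v).$$

**Lemma 3.4.** *We have $L_F\ge1/10$ and $\sum_{v\in V(F)}w_F(v)^2\le108$.*

*Proof.* We use the following fact twice. Every point of a disk of radius at least $\rho$ lies in a subdisk of radius $\rho$.

Let $e\ne e'$ be edges, and let $d=\|p_e-p_{e'}\|_2$. At least three disks contain $p_e$ or $p_{e'}$. So there are three unit disks with disjoint interiors whose centres lie within distance $1+d$ of $p_e$. Two of the centres subtend an angle of at most $120^\circ$ at $p_e$, so $2\le\sqrt3(1+d)$. Thus $d>0.15$, and $L_F\ge0.15/\sqrt2-2\delta\ge1/10$.

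Put $\rho_v=\min\{r_v,L_F\}$. Since $|I_F(v)|\le2r_v+2\delta\le3r_v$, we have $w_F(v)\le3\rho_v/L_F$. For each $v\in V(F)$, choose a subdisk of $D_v$ of radius $\rho_v$ that contains $p_e$ for some $e\in F$. These subdisks have disjoint interiors and lie in a square of side $5L_F+2\delta\le6L_F$. Comparing areas gives $\sum_v\rho_v^2\le12L_F^2$, and the bound follows. ∎

A *cut* of $F$ is a number $a$ that lies strictly between the least and greatest values of $\xi_F(q_e)$ for $e\in F$, and differs from $\xi_F(q_e)$ for all $e\in E(H)$. The line $\xi_F=a$ splits $F$ into two nonempty parts, according to the positions of the points $q_e$. The cut *hits* the set
$$Z(F,a)=\{v\in V(F):a\in I_F(v)\},$$
on which $\omega_F$ is positive. The cut is *light* if $\omega_F(Z(F,a))\le t$. For a given $F$ there are at most $|E(H)|$ different sets $Z(F,a)$.

**Lemma 3.5.** *Let $|P|\le m$ and $|F|\ge2$. Then $F$ has a light cut $a$ such that $P\cap Z(F,a)\in\mathrm{Tr}_t(Z(F,a),\omega_F)$ and $|a-\xi_F(q_e)|>\delta$ for every $e\in E(H)$.*

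*Proof.* Choose $a$ uniformly from the interval of length $L_F$ spanned by $F$, and write $Z=Z(F,a)$. A vertex $v$ belongs to $Z$ with probability at most $w_F(v)$. Therefore
$$\mathbb E\,\omega_F(Z)\le\mu\sum_vw_F(v)^2\le108\mu,\qquad \mathbb E\,\bar\omega_F(P\cap Z)\le\frac{|P|}{\mu}\le\mu.$$
By Markov's inequality, these quantities exceed $t$ with probability at most $0.54$ and $0.005$, respectively. The number $a$ is within $\delta$ of some $\xi_F(q_e)$ with probability at most $2\delta|E(H)|/L_F\le0.1$. These probabilities sum to less than one. ∎

*Proof of Theorem 3.2.* Let $\mathcal R$ be the family of nonempty sets $\{e:q_e\in R\}$, where $R$ is an axis-parallel rectangle. It has $O(n^4)$ members. Let $\mathcal X$ consist of $\emptyset$ and all members of $\mathrm{Tr}_t(Z(F,a),\omega_F)$, over all $F\in\mathcal R$ with $|F|\ge2$ and all light cuts $a$ of $F$. Output
$$\mathcal S=\bigl\{\bigl(F,\ \partial F\cap(X_1\cup X_2\cup X_3\cup X_4)\bigr):\ F\in\mathcal R\text{ flat},\ X_1,\dots,X_4\in\mathcal X\bigr\}.$$
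By Lemma 3.3, this scheme has width at most $4t$ and is computed in the stated time.

Fix $P$ with $|P|\le m$. Starting from $E(H)$, split every node with at least two edges by a cut from Lemma 3.5. This gives a branch decomposition.

Start also with an open square containing all disks and all points $q_e$, and divide it recursively by the same lines. Each node $F$ receives an open rectangle $R_F$. Every side of $R_F$ lies on the initial square or on the cutting line of a proper ancestor of $F$. The cutting lines stay farther than $\delta$ from all points $q_e$. Hence no $p_e$ lies on the boundary of $R_F$, and
$$F=\{e:q_e\in R_F\}=\{e:p_e\in R_F\}.$$
In particular, $F\in\mathcal R$.

We next show that $F$ is flat. For $v\in V(F)$, the interior of $D_v$ meets $R_F$. If $v\in\partial F$, then $D_v$ also contains a point outside the closure of $R_F$, so its interior meets the boundary of $R_F$. Place $v$ in the interior of $D_v$: on the boundary of $R_F$ if $v\in\partial F$, and inside $R_F$ otherwise. Draw each edge $uv\in F$ as two segments meeting at $p_{uv}$. The disks and the rectangle are convex, and the contact points are distinct. So this is a drawing without crossings in the closed rectangle.

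Finally, let $v\in P\cap\partial F$, and take edges $e\in F$ and $e'\notin F$ at $v$. The line through some side of $R_F$ separates $q_e$ from $q_{e'}$. This line comes from the cut $a$ of an ancestor $F'$, and then $v\in Z(F',a)$. So $P\cap\partial F$ is covered by at most four sets $P\cap Z(F',a)$, one for each side. Each of them belongs to $\mathcal X$, and hence $(F,P\cap\partial F)\in\mathcal S$. ∎

## 4 Dynamic Programming

We now give one algorithm that serves all our applications on map graphs.

**Definition 4.1.** A *specification* consists of a finite set $\Sigma$ of colours, subsets $\Sigma_0,\Sigma_1,\dots,\Sigma_r\subseteq\Sigma$, and CMSO sentences $\varphi_1,\dots,\varphi_r$ whose models have treewidth at most some constant $\eta$.

A *colouring* of $H$ gives each vertex and edge a colour or leaves it blank. An edge with a blank end must be blank.

- The *support* is the set of coloured vertices.
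- The *size* is the number of vertices with a colour in $\Sigma_0$.
- For $1\le i\le r$, the $i$-th *layer* is the coloured graph formed by the support and the edges with a colour in $\Sigma_i$.

The input includes costs in $\mathbb Z\cup\{\infty\}$. Each vertex has a cost depending on its colour. Each edge has a cost depending on its colour and the colours of its ends. Here blank counts as a colour, and infinite costs serve to forbid choices. A colouring is *valid* if its total cost is finite and its $i$-th layer satisfies $\varphi_i$ for every $i$.

**Theorem 4.2.** *Fix a specification. Given a planar graph $H$, costs and an integer $k$, a cheapest valid colouring of size $k$, if there is one, can be found*

*(a) in time $2^{O(\mathrm{tw}(H))}n^{O(1)}$;*

*(b) in time $2^{O(\sqrt m)}n^{O(1)}$, given an integer $m$ such that every valid colouring of size $k$ has a support of at most $m$ vertices.*

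The next lemma bounds the number of states. Its proof combines protrusion decompositions [FLMS12] with the counting of planar graphs, as in [BST20].

**Lemma 4.3.** *Fix $\varphi$ and $\eta$. Let $F$ be flat, and let $X\subseteq\partial F$ have at most $t$ vertices. To every coloured subgraph $J$ of $H[F]$ that contains $X$ and has treewidth at most $\eta$, we can assign in polynomial time a coloured planar graph on $O(t+1)$ vertices, its skeleton. Graphs with isomorphic skeletons are interchangeable with boundary $X$.*

*Proof.* Fix one disk drawing of $H[F]$, and let $x_1,\dots,x_{|X|}$ be the order of $X$ along the circle.

Compute a rooted tree decomposition of $J$ of width at most $\eta$. For each vertex of $X$ mark one node containing it, and close the marked set under least common ancestors. At most $2t$ nodes are marked, and each component of the unmarked part of the tree has at most two marked neighbours. Let $Y$ be the union of the marked bags. Then $X\subseteq Y$, $|Y|\le2t(\eta+1)$, and every component of $J-Y$ has at most $2(\eta+1)$ neighbours in $Y$.

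For each set $N$ that occurs as such a neighbourhood, let $J_N$ consist of $N$, all components with neighbourhood $N$, and all edges with an end in these components. Order $N$ arbitrarily. The skeleton is obtained from $J[Y]$ as follows, using new colours.

- For each $N$, add a vertex $z_N$ adjacent to $N$. Colour it by the type of $J_N$ with boundary $N$ (Proposition 2.5). Colour each edge $z_Ny$ by the position of $y$ in $N$.
- Add a path $y_1x_1y_2x_2\cdots y_{|X|}x_{|X|}$, where the $y_i$ are new vertices of one further colour.

Without the path, the skeleton arises from $J$ by contracting one component for each $N$ and deleting the others. The path can be drawn outside the disk. So the skeleton is planar.

There are at most $|Y|+1$ sets $N$ of size at most one. By Euler's formula, there are at most $3|Y|$ of size two and at most $2|Y|$ of larger size. Thus the skeleton has $O(t+1)$ vertices.

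Suppose that $J$ and $J'$ have isomorphic skeletons. The isomorphism fixes $X$ pointwise, because it preserves the added path and its end $y_1$. So, up to renaming vertices outside $X$, the graph $J'$ arises from $J$ by replacing each $J_N$ by a graph of the same type. In any gluing along $X$, the graph $J_N$ meets the rest only in $N$. Hence each replacement preserves the truth value of $\varphi$. ∎

**Lemma 4.4.** *Let $H$ have no isolated vertices, and let $\mathcal S$ be a flat scheme of width $t$ for $H$. Suppose that $\mathcal S$ captures the support of some cheapest valid colouring of size $k$. Then a cheapest valid colouring of size $k$ can be found in time $2^{O(t)}(|\mathcal S|n)^{O(1)}$.*

*Proof.* A *partial solution* for $(F,X)\in\mathcal S$ is a colouring of $H[F]$ of finite cost whose support meets $\partial F$ exactly in $X$ and whose layers have treewidth at most $\eta$. Its *signature* consists of its colours on $X$, its size, and the isomorphism classes of the skeletons of its layers. By Proposition 2.4, there are $2^{O(t)}n$ signatures for each pair.

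We fill tables $\mathcal A[F,X]$ in order of increasing $|F|$. If $|F|=1$, every partial solution for $(F,X)$ is a *candidate*. Otherwise, the candidates are the partial solutions for $(F,X)$ that are unions of an entry of $\mathcal A[F_1,X_1]$ and an entry of $\mathcal A[F_2,X_2]$. Here $F=F_1\uplus F_2$, and the two entries must agree on their common vertices. For each signature, we store one cheapest candidate. We output a cheapest valid colouring of size $k$ in $\mathcal A[E(H),\emptyset]$. The running time is as stated.

For correctness, take a cheapest valid colouring $\lambda$ of size $k$ with captured support, and the corresponding branch decomposition. Visit its nodes, children first. We modify $\lambda$ while maintaining three properties.

1. It is a cheapest valid colouring of size $k$.
2. Its support meets the boundary of each unvisited node as it did originally.
3. Its restriction to each maximal visited node is a table entry.

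When we visit $F$, let $X$ be the intersection of the support with $\partial F$. By property 2, $(F,X)\in\mathcal S$. The layers of the restriction of $\lambda$ to $H[F]$ are subgraphs of models, so they have treewidth at most $\eta$. By property 3, this restriction is therefore a candidate.

Replace it by the stored candidate with the same signature. The size and the colours on $\partial F$ do not change, and the cost does not increase. By Lemma 4.3, every layer remains a model. Only $F$ and $V(F)\setminus\partial F$ are recoloured. Every unvisited node, and every other maximal visited node, either contains $F$ or is disjoint from it. So all three properties persist.

After the root is visited, $\lambda$ belongs to $\mathcal A[E(H),\emptyset]$. ∎

*Proof of Theorem 4.2.* We may add vertices and edges that are forced to be blank. For (a), make $H$ 2-connected and apply Proposition 2.2. The pairs $(F,X)$, for all nodes $F$ and all $X\subseteq\partial F$, form a flat scheme that captures every set. For (b), triangulate $H$ and apply Theorem 3.2. In both cases, finish with Lemma 4.4. ∎

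## 5 Feedback Vertex Set

We treat Feedback Vertex Set as a case of a general deletion problem.

**Theorem 5.1.** *Fix a CMSO$_1$ sentence $\psi$ whose models have treewidth at most a constant $\eta$. Given a map graph $G$ with integer vertex weights and an integer $k$, one can find in time $2^{O(\sqrt k)}n^{O(1)}$ a minimum-weight set $S$ such that $|S|\le k$ and $G-S$ satisfies $\psi$, if there is one. The same holds if $G[S]$ is also required to be connected.*

Excluding a fixed minor is expressible in CMSO$_1$, and excluding a planar minor bounds the treewidth [RST94]. So the theorem covers the first two rows of Table 1.

**Observation 5.2.** *If a bipartite graph has a half-square of treewidth at most $\eta$, then its own treewidth is at most $\eta+1$.*

*Proof.* The neighbourhood of a special vertex $s$ is a clique of the half-square, so it lies in some bag. Attach to that bag a leaf bag consisting of $s$ and its neighbours. ∎

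*Proof of Theorem 5.1.* Apply Proposition 2.1 to $B$ with $g=(\eta+2)\lceil\sqrt{k+1}\,\rceil$. If it finds a grid, then $B$ contains $k+1$ disjoint models of the $(\eta+2)\times(\eta+2)$ grid. Any set $S$ of at most $k$ vertices misses one of them, so $\mathrm{tw}(B-S)\ge\eta+2$. By Observation 5.2, there is no solution.

Otherwise $\mathrm{tw}(B)=O(\sqrt k)$, and we use Theorem 4.2(a). The costs force every special vertex to have the colour *special*, and every vertex of $G$ to be *kept* or *deleted*. A deleted vertex costs its weight, and the size counts deleted vertices. The costs also force an edge to have colour 1 exactly when its end in $G$ is kept.

The first layer consists of the edges of colour 1. The sentence $\varphi_1$ says that every edge joins a kept vertex to a special vertex, and that the half-square on the kept vertices satisfies $\psi$. It is obtained from $\psi$ by restricting quantifiers to kept vertices and replacing adjacency by "distinct, with a common neighbour". Its models have treewidth at most $\eta+1$.

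In the basic version, all other edges are blank. In the connected version they may instead have colour 2, and these edges form a second layer. The sentence $\varphi_2$ says that this layer is a forest with all deleted vertices in one component. Such a forest exists exactly when the deleted set induces a connected subgraph of $G$.

We run the algorithm for each of the sizes $0,\dots,k$ and return the best solution. ∎

## 6 Longest Cycle

In this section we use both parts of Theorem 4.2. We assume $k\ge3$.

**Theorem 6.1.** *On map graphs, Longest Cycle, Longest Path and Exact $k$-Cycle can be solved in time $2^{O(\sqrt k)}n^{O(1)}$. Given integer vertex weights, a minimum-weight cycle or path on exactly $k$ vertices can be found in the same time.*

The proof rests on a variant of the classical link between Hamiltonian line graphs and closed trails [HN65].

**Lemma 6.2.** *Let $W\subseteq V(G)$ with $|W|\ge3$. Then $G$ has a cycle with vertex set $W$ if and only if we can choose $a(v),b(v)\in N_B(v)$, possibly equal, for all $v\in W$ so that the following holds. The multigraph $M$ formed by the edges $a(v)b(v)$, one for each $v\in W$, is connected and has no vertex of odd degree. The same holds for paths if up to two vertices of odd degree are allowed.*

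*Proof.* An Euler tour or trail of $M$ orders $W$ so that consecutive vertices share a special neighbour. This order is a cycle or path in $G$.

Conversely, given a cycle $v_1\cdots v_k$, choose a common special neighbour $s_i$ of $v_i$ and $v_{i+1}$, with indices modulo $k$. Put $a(v_i)=s_{i-1}$ and $b(v_i)=s_i$. The edges of $M$ then form a closed trail. For a path, do the same with $s_0=s_1$ and $s_k=s_{k-1}$ to obtain a trail. ∎

*Proof of Theorem 6.1.* We express Lemma 6.2 by a specification on $B$ with three layers. A vertex of $G$ is blank or *used*, and the size counts used vertices. A used vertex costs its weight. A special vertex is blank or is coloured by a pair of bits. An edge is blank or is coloured by a nonempty subset of $\{1,2,3\}$ other than $\{3\}$. It belongs to the layers named in its colour.

- For $i=1,2$, the sentence $\varphi_i$ says that every edge joins a used vertex to a special vertex, every used vertex has degree one, and the degree of each special vertex has the parity of its $i$-th bit.
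- The sentence $\varphi_3$ says that the layer is a tree and that no special vertex has two different bits. For paths, up to two such vertices are allowed.

All models are forests. The first two layers specify $a(v)$ and $b(v)$. The two bits of a special vertex differ exactly when its degree in $M$ is odd. The third layer is a spanning tree of the union of the first two, so it certifies that $M$ is connected. Thus the sets of used vertices of valid colourings of size $k$ are exactly the vertex sets of cycles, or paths, on $k$ vertices.

Every such colouring has a support of at most $3k$ vertices. Theorem 4.2(b) therefore solves the exact and weighted problems, and with them Longest Path.

For Longest Cycle, apply Proposition 2.1 to $B$ with $g=2\lceil\sqrt k\,\rceil$. A grid of even side is Hamiltonian. So a grid minor gives a cycle of length at least $4k$ in $B$, and hence one of length at least $k$ in $G$. Otherwise $\mathrm{tw}(B)=O(\sqrt k)$, and we apply Theorem 4.2(a) for every size from $k$ to $|V(G)|$. ∎

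**Corollary 6.3.** *In a planar digraph with integer arc weights, a minimum-weight directed cycle or path on exactly $k$ vertices can be found deterministically in time $2^{O(\sqrt k)}n^{O(1)}$.*

*Proof.* Replace each arc $(u,v)$ by an undirected path $u,x,y,v$, and charge its weight to $x$. Apart from blank, allow only colour 0 for original vertices, colour 1 for the vertices $x$, and colour 2 for the vertices $y$. The size counts colour 0.

Use one layer, which must be a cycle, or a path whose ends have colour 0. Require that each vertex of degree two and colour $i$ has neighbours of colours $i-1$ and $i+1$ modulo 3. Valid colourings of size $k$ then correspond to the desired directed cycles or paths. Apply Theorem 4.2(b) with $m=3k$. ∎

## 7 Cycle Packing

**Theorem 7.1.** *On map graphs, one can decide in time $2^{O(\sqrt k)}n^{O(1)}$ whether there are $k$ vertex-disjoint cycles.*

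Call a triangle of $G$ *special* if it lies in the neighbourhood of one special vertex. As in [FLPSZ19, Section 6], we choose a packing with as many special triangles as possible. An exchange argument is used there to bound the number of edges crossing one bag. Applied to the whole packing, the same kind of exchange shows that the remaining cycles form a cactus in $B$.

**Lemma 7.2.** *Suppose that $G$ has $k$ vertex-disjoint cycles. Then it has such a packing consisting of special triangles and a family $\mathcal C$ of other cycles, with the following property. Each $C\in\mathcal C$ lifts to a cycle $\widehat C$ of $B$, of length $2|C|$ and with non-special vertices $V(C)$, and the union of the lifts contains no other cycle.*

*Proof.* Take a packing of $k$ cycles with the most special triangles, and let $\mathcal C$ consist of its other cycles. No special vertex is adjacent to three vertices of a cycle $C\in\mathcal C$, since we could then replace $C$ by a special triangle. For each edge of $C$, choose a special vertex adjacent to both its ends. The chosen vertices are distinct, and they define $\widehat C$.

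Let $I$ be the bipartite graph that joins each $C\in\mathcal C$ to the special vertices of $\widehat C$. We claim that $I$ is a forest. Suppose it has a cycle $C_1s_1C_2s_2\cdots C_\ell s_\ell$, where $\ell\ge2$ and indices are modulo $\ell$. Let $e_i$ and $f_i$ be the edges of $C_i$ for which $s_i$ and $s_{i-1}$ were chosen. These edges are distinct, so there is a vertex $u_i\in f_i\setminus e_i$. The sets
$$e_i\cup\{u_{i+1}\}\subseteq N_B(s_i),\qquad i=1,\dots,\ell,$$
are $\ell$ disjoint special triangles on vertices of $C_1,\dots,C_\ell$. Substituting them for these cycles contradicts the choice of the packing.

Distinct lifts meet only in special vertices. Suppose a cycle in their union uses edges of more than one lift. It then switches between lifts at two or more distinct special vertices. This gives a closed walk in $I$ that never immediately backtracks, which is impossible in a forest. ∎

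*Proof of Theorem 7.1.* Apply Proposition 2.1 to $B$ with $g=3\lceil\sqrt k\,\rceil$. A grid minor gives $k$ disjoint cycles of length at least eight in $B$, and hence $k$ disjoint cycles in $G$. So assume that $\mathrm{tw}(B)=O(\sqrt k)$.

A special vertex is blank or has the colour *special*. A vertex of $G$ is blank, *pendant*, *plain* or *marked*. There is one edge colour and one layer, whose sentence says the following.

1. Every edge joins a special vertex to a non-special vertex. Pendant vertices have degree one, and plain and marked vertices have degree two.
2. The number of pendant neighbours of each special vertex is divisible by three.
3. Every edge without a pendant end lies on exactly one cycle.
4. Every cycle has length at least six and contains exactly one marked vertex.

In a model, each block is an edge, a cycle or an isolated vertex, so the treewidth is at most two. A pendant vertex costs $-1$ and a marked vertex costs $-3$. We take $\Sigma_0=\emptyset$ and ask for size zero.

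In a valid colouring, the pendant neighbours of each special vertex split into triangles of $G$. The cycles of the layer are edge-disjoint, so they share no vertex of $G$. Each of them gives a cycle of $G$, and their number equals the number of marked vertices. Hence a valid colouring of cost at most $-3k$ yields $k$ disjoint cycles.

Conversely, take a packing from Lemma 7.2. Use the lifts, mark one vertex of $G$ on each, and attach the vertices of each special triangle to its special vertex as pendant vertices. This is a valid colouring of cost $-3k$. Theorem 4.2(a) completes the proof. ∎

## 8 Minor-Free Graphs

The results on cycles and paths of exact length do not need planarity, at the price of randomization. Fix an integer $h$. All constants in this section may depend on $h$, and we assume $k\ge3$.

**Theorem 8.1.** *A minimum-weight cycle or path on exactly $k$ vertices can be found in time $2^{O(\sqrt k)}n^{O(1)}$, with probability at least $9/10$, in*

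*(a) arc-weighted digraphs whose underlying graph is $K_h$-minor-free, where cycles and paths are directed;*

*(b) vertex-weighted half-squares of given $K_h$-minor-free bipartite graphs.*

The main step is an analogue of Theorem 3.2.

**Theorem 8.2.** *Given a $K_h$-minor-free graph $H$ with at least one edge and an integer $m\ge1$, one can sample in time $2^{O(\sqrt m)}n^{O(1)}$ a scheme of width $O(\sqrt m)$ that captures each fixed set of at most $m$ vertices with probability at least $9/10$.*

We first need a substitute for the random line. For positive weights $\omega$, a partition $(V_1,S,V_2)$ of $V(H)$ is *balanced* if no edge joins $V_1$ to $V_2$ and both have weight at most $\frac23\omega(V(H))$. Separators whose cost is bounded by the Euclidean norm of the cost vector are well known; see [Dji00] for planar graphs and [BLR10] for related bounds. We include a proof, which is the argument of Alon, Seymour and Thomas [AST90] with costs added.

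**Lemma 8.3.** *Given a $K_h$-minor-free graph $H$, weights $\omega$, and positive integer vertex costs $c$ in unary, one can find in polynomial time a balanced partition with $c(S)\le\kappa\|c\|_2$, where $\kappa=2h^{3/2}$.*

*Proof.* Put $r=\lceil\sqrt h\,\|c\|_2\rceil$. Call a set *heavy* if it has more than half the total weight. It suffices to find $S$ with $c(S)\le hr$ such that $H-S$ has no heavy component, since the components can then be grouped greedily into $V_1$ and $V_2$.

We maintain a heavy connected set $C$ and pairwise adjacent connected sets $T_1,\dots,T_j$, all these sets being disjoint, such that
$$N(C)\subseteq T_1\cup\dots\cup T_j,\qquad c(N(C)\cap T_i)\le r\ \text{ for all } i.$$
Since $H$ has no $K_h$ minor, $j<h$. Initially $C$ is a heavy component and $j=0$. If there is no heavy component, we return $S=\emptyset$.

In each round, discard every $T_i$ with no neighbour in $C$, and put $A_i=N(T_i)\cap C$. We find a set $Z\subseteq C$ with $c(Z)\le r$ such that either

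(i) $Z$ is nonempty, connected, and meets every $A_i$; or

(ii) no component of $H[C]-Z$ meets every $A_i$.

If $j=0$, any single vertex satisfies (i). Otherwise take $j$ copies of $H[C]$ with the same costs. For each $i<j$ and each $v\in A_{i+1}$, add an arc from $v$ in copy $i$ to $v$ in copy $i+1$. Let $d(x)$ be the least cost of a path from $A_1$ in copy 1 to $x$, counting both ends.

If $d(x)\le r$ for some $x$ in copy $j$, projecting this path to $C$ gives (i). Otherwise, for each $\theta\in\{1,\dots,r\}$, every path from $A_1$ in copy 1 to copy $j$ meets the set
$$\{x:\ d(x)-c(x)<\theta\le d(x)\}.$$
A vertex $x$ lies in at most $c(x)$ of these $r$ sets. So one of them has cost at most $j\|c\|_2^2/r\le r$, and its projection satisfies (ii).

If $H[C]-Z$ has no heavy component, return $S=N(C)\cup Z$. Otherwise let $C'$ be its heavy component. In case (i), add $Z$ as $T_{j+1}$ and replace $C$ by $C'$.

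In case (ii), choose $i$ with $C'\cap A_i=\emptyset$. Let $T_i'$ be the component of $H[T_i\cup(C\setminus C')]$ containing $T_i$. Let $C''$ be the component of $H[C\setminus T_i']$ containing $C'$. By the maximality of $T_i'$, a vertex of $C''$ adjacent to $T_i'$ must lie in $C'$. Since $C'$ misses $A_i$, its neighbours in $T_i'$ lie in $C\setminus C'$, and hence in $Z$. So replacing $T_i,C$ by $T_i',C''$ preserves the invariant. Moreover, $C''\ne C$ because $\emptyset\ne A_i\subseteq T_i'$.

Thus $C$ shrinks in every round, and the procedure terminates. ∎

**Lemma 8.4.** *There is an integer $D=D(h)\geq 1$ with the following property. Given a $K_h$-minor-free graph $H$ and weights $\omega$, one can in polynomial time compute positive rationals $w(v)$ with $\sum_vw(v)^2\le D$, and sample a balanced partition with $\Pr[v\in S]\le w(v)$ for all $v$.*

*Proof.* Let $N=|V(H)|$ and $c_0\equiv1$. For $i=1,\dots,N$, let $S_i$ be the separator from Lemma 8.3 for the costs $c_{i-1}$, and put $c_i=c_{i-1}+\mathbf 1_{S_i}$. Then
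$$\|c_i\|_2^2\le\|c_{i-1}\|_2^2+3c_{i-1}(S_i)\le(\|c_{i-1}\|_2+2\kappa)^2.$$
So $w=c_N/N$ satisfies $\|w\|_2\le1+2\kappa$. Output one of the $N$ partitions uniformly at random. ∎

We no longer have rectangles with four sides, so old separators accumulate on the boundary. To compensate, we increase the weights of old vertices at each step. Balance keeps the total weight bounded, while the reciprocal weights decay geometrically. We also try each step twice, as in the recursive contraction algorithm of Karger and Stein [KS96].

*Proof of Theorem 8.2.* Put $\mu=\lceil\sqrt m\,\rceil$ and $t=110D\mu$. A *call* is a triple $(F,A,\omega)$, where $F$ is a nonempty edge set, $\partial F\subseteq A\subseteq V(F)$, and $\omega$ is a positive weight function on $V(F)$ with $\omega(V(F))\le t$. The first call has $F=E(H)$, $A=\emptyset$ and $\omega\equiv1/|V(H)|$.

A call adds to the scheme all pairs $(F,X\cap\partial F)$ with $X\in\mathrm{Tr}_t(A,\omega)$. If $A=V(F)$, it also adds the pairs $(F',X\cap\partial F')$ for the same sets $X$ and all nodes $F'$ of one arbitrary branch decomposition of $F$, and stops. Otherwise it performs two independent *trials*, each as follows.

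1. Apply Lemma 8.4 to $H[F]$ and $\omega$, obtaining $w$ and $(V_1,S,V_2)$.
2. Put $\omega'=\frac54\omega$ on $V_1\cup V_2$ and $\omega'=\mu w$ on $S$. Abandon the trial if $\omega'(S)>t/6$.
3. Let $F_1$ be the set of edges of $F$ with an end in $V_1$, and let $F_2=F\setminus F_1$. For each nonempty $F_j$, make the call $(F_j,(A\cup S)\cap V(F_j),\omega'|_{V(F_j)})$.

The new calls are legal. Indeed, $\partial F_j\subseteq\partial F\cup S$ and $V(F_j)\subseteq V_j\cup S$, and
$$\omega'(V(F_j))\le\tfrac54\cdot\tfrac23t+\tfrac16t=t.$$

At depth $d$, a vertex of $V(F)\setminus A$ has never been in a separator, so its weight is $(5/4)^d/|V(H)|$. This is at most $t$, so the depth is $O(\log(nt))$. Each call has at most four children, and hence there are $(nt)^{O(1)}$ calls. Lemma 3.3 now gives the width and the running time.

Fix $P$ with $|P|\le m$. A call is *good* if $\bar\omega(P\cap A)\le t$. It *succeeds* if it and its descendants add $(F',P\cap\partial F')$ for all nodes $F'$ of some branch decomposition of $F$. We show, by induction from the greatest possible depth, that a good call succeeds with probability at least $0.9$.

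A good call adds $(F,P\cap\partial F)$, and if $A=V(F)$ it always succeeds. Otherwise consider one trial. As in Lemma 3.5,
$$\mathbb E\,\omega'(S)\le D\mu,\qquad \mathbb E\,\overline{\omega'}(P\cap S)\le\mu.$$
So with probability at least $1-\frac6{110}-\frac5{110}=0.9$, the trial is not abandoned and $\overline{\omega'}(P\cap S)\le t/5$. In that case its calls are good, because
$$\overline{\omega'}(P\cap(A\cup S))\le\tfrac45t+\tfrac15t=t.$$
If they succeed, so does the current call. Thus one trial brings success with probability at least $0.9^3$. Both trials fail with probability at most $(1-0.9^3)^2<0.1$.

The first call is good, which proves the theorem. ∎

These schemes need not be flat, so we replace skeletons by the rank-based approach. For partitions $\Pi,\Pi'$ of a set, $\Pi\vee\Pi'$ denotes their finest common coarsening.

**Proposition 8.5** ([BCKN15]). *Given a family $\mathcal P$ of partitions of a nonempty set $X$, each with a cost, one can select at most $2^{|X|}$ of them in time $2^{O(|X|)}(|\mathcal P|n)^{O(1)}$ so that the following holds. Whenever $\Pi\in\mathcal P$ and $\Pi\vee\Pi'=\{X\}$, some selected partition $\Pi^*$ of no greater cost satisfies $\Pi^*\vee\Pi'=\{X\}$.*

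*Proof of Theorem 8.1.* Both problems take the following form on a $K_h$-minor-free graph $H$, from which we delete isolated vertices. Each edge is unused or is used in one of two modes, at a cost. The used edges must form a connected graph and have a prescribed *count*. Every vertex must have an admissible *state*.

In (a), $H$ is the underlying graph and the modes are the available directions. The count is $k$ for cycles and $k-1$ for paths. The state is the pair of in-degree and out-degree, each truncated at two, and it must be $(0,0)$ or $(1,1)$. For paths, we try all choices of the two ends and require $(0,1)$ and $(1,0)$ there.

In (b), $H$ is the bipartite graph and the modes are the multiplicities one and two. The count, with multiplicity, is $2k$. The state is the degree truncated at three, together with the parity of the degree. Non-special vertices must have degree zero or two, and special vertices must have even degree. For paths, we try all choices of at most two special vertices that must have odd degree instead. Each copy of an edge costs half the weight of its non-special end. This formulation is correct by Lemma 6.2, which does not use planarity.

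A solution touches at most $3k$ vertices. Sample a scheme by Theorem 8.2 with $m=3k$, and assume that it captures the vertices touched by an optimal solution.

We run the procedure of Lemma 4.4 with two changes. First, a partial solution for $(F,X)$ is now a choice of modes on $F$ that touches no vertex of $\partial F\setminus X$ and gives admissible states to all of $V(F)\setminus\partial F$. Candidates are again unions of table entries.

Second, we group the candidates by their count and their states on $X$. From each group we store:

- one cheapest candidate whose used edges form a connected or empty graph;
- if $X\ne\emptyset$, the candidates selected by Proposition 8.5 among those all of whose components meet $X$. A candidate defines a partition of $X$ by its components, with untouched vertices as singletons.

Each table has $2^{O(\sqrt k)}n^{O(1)}$ entries.

It remains to check the replacement step at a node $F$. If the current solution uses no edge of $F$, its restriction is the only candidate of count zero, and it is stored. If it uses only edges of $F$, replace it by the stored connected candidate of its group. Otherwise $X\neq\emptyset$, and every component on either side of $\partial F$ meets $X$. The edges outside $F$ define a partition $\Pi'$ of $X$, and Proposition 8.5 supplies a stored replacement that keeps the solution connected.

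In every case the count and the states on $\partial F$ are preserved, and the cost does not increase. A state shows whether its vertex is touched, so the touched vertices on $\partial F$ are preserved too. As in Lemma 4.4, the table at the root therefore contains an optimal solution. ∎

## 9 Conclusion

Every problem solved in [FLPSZ19], as well as Exact $k$-Cycle, admits a deterministic $2^{O(\sqrt k)}n^{O(1)}$-time algorithm on map graphs. We leave the following questions open.

- Can Theorem 8.2 be derandomized?
- The polynomial factor in Theorem 3.2 is large. Can Exact $k$-Cycle be solved in time $2^{O(\sqrt k)}n$, even on planar graphs?
- Do Longest Cycle and Longest Path have polynomial Turing kernels on map graphs? This question of [FLPSZ19] is not addressed here.
- In view of the reported failure of the Exponential Time Hypothesis, can any of these problems be solved in time $2^{o(\sqrt k)}n^{O(1)}$ on planar graphs?
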